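\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cm}{\overline{\mathcal{M}}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{definition}{Definition}[section]
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\title{Symplectic balls that cannot grow.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find obstructions to symplectic embeddings of balls that come neither from the volume nor from Gromov--Witten invariants. In every even dimension at least $8$, the Gromov width can take infinitely many values on cohomologous, deformation equivalent forms. Moreover, many closed symplectic manifolds contain arbitrarily small balls that cannot be enlarged by a factor $1+\eps$.
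\end{abstract}

\section*{Introduction}
Let $B(c)\subset\C^n$ be the closed ball of capacity $c=\pi r^2$. The Gromov width $w(M,\om)$ is the supremum of the capacities of the balls that embed symplectically into $M$. Two symplectic forms are deformation equivalent if a path of symplectic forms joins them. In dimension $4$, McDuff \cite{mcduff98} proved by inflation a theorem which contains the following statement.

\begin{thm}[McDuff]\label{mcduff}
On a closed rational or ruled $4$-manifold, cohomologous and deformation equivalent symplectic forms are isotopic, and any two symplectic embeddings of $B(c)$ are isotopic.
\end{thm}

Opshtein \cite{opshtein} recovered the second assertion for $\P^2$ by means of polarizations, and extended it to maximal packings by two balls. Theorem \ref{mcduff} has two quantitative consequences:
\begin{itemize}
\item[(A)] the Gromov width depends only on the cohomology class and the deformation class of the form;
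\item[(B)] every embedding of $B(c)$ extends to $B(c')$ whenever $c<c'<w(M,\om)$.
\end{itemize}
Both are much weaker than uniqueness up to isotopy, and one could hope that they hold in all closed manifolds. Property (A) would follow if the volume and the Gromov--Witten invariants of the blow-up gave all the obstructions to embedding a ball, as they do in the computations of \cite{mcpo,biran,lms}. Property (B) for small $c$ would follow from a positive answer to the question whether small balls behave like points (see the introduction of \cite{akp}). We show that both properties fail.

\begin{thm}\label{width}
For each $n\geq4$ there are a rational projective manifold $M$ of complex dimension $n$, a K\"ahler form $\om$, and symplectic forms $\om_1,\om_2,\dots$ on $M$, all cohomologous and deformation equivalent to $\om$, such that
$$
w(M,\om_1)<w(M,\om_2)<\dots<w(M,\om).
$$
\end{thm}

These forms have the same volume and the same Gromov--Witten invariants in every genus, and so do their blow-ups. The manifold $M$ is $\P^n$ blown up along a linear subspace of codimension $2$ and a plane cubic.

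The failure of (B) is much more widespread.

\begin{thm}\label{stuck}
Let $(M,\om)$ be a closed simply connected symplectic manifold of dimension $2n\geq8$ with $b_3(M)\neq0$. There is $c_0>0$ with the following property. If an integer $k\geq2$ and a class $A\in H_2(M;\Z)$ satisfy
$$
c_1(A)=(k-1)(n-1)+2\qquad\text{and}\qquad 0<c:=\frac{\om(A)}{k}<c_0,
$$
then some symplectic embedding $B(c)\hookrightarrow M$ does not extend to a symplectic embedding of $B\big(\frac{k}{k-1}c\big)$.
\end{thm}

\begin{cor*}
Assume in addition that $c_1$ and $[\om]$ are linearly independent, and that $c_1(A_0)\equiv2 \bmod (n-1)$ for some $A_0\in H_2(M;\Z)$. Then for every $\eps>0$ there is a dense set of $c\in(0,c_0)$ for which some embedding of $B(c)$ does not extend to $B((1+\eps)c)$.
\end{cor*}

This applies for instance to the product of a cubic threefold with $\P^{n-3}$, with any non-monotone K\"ahler form. A fixed closed manifold can thus contain almost maximal balls at all small scales. Such a ball is of course not isotopic to a standard one, since the latter extends. The content of the theorem is the bound on its growth.

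The invariant behind both results is a circle of holomorphic spheres which appears along a path of symplectic forms. This idea is due to McDuff \cite{mcduff87}, who used it to find cohomologous, deformation equivalent forms that are not isotopic. Smith and Ward \cite{smithward} have recently recast it in cohomological terms and found further examples. Our local model adds normal directions to the simultaneous resolution of a node, which Kronheimer \cite{kronheimer} and Seidel \cite{seidel} used to study families of symplectic forms and squared Dehn twists. There are two new points. First, in dimension at least $8$ the model is concentrated near a subcritical isotropic submanifold, so an $h$-principle places it in a prescribed homology class. Second, the WDVV equation couples the circle of spheres to the ordinary Gromov--Witten invariants, and this turns an obstruction to isotopy into an inequality between areas. Our use of this equation on a blow-up is close to Gathmann's \cite{gathmann}.

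The argument uses the virtual fundamental class in genus $0$, through the properties listed in section \ref{countsec}. It gives nothing in dimensions $4$ and $6$, nor for $\P^n$.

Section \ref{modelsec} describes the local model. Section \ref{countsec} defines the invariant and establishes the relation it satisfies. In section \ref{applisec} we prove theorems \ref{width} and \ref{stuck}, granting the existence of a path of forms with non-zero invariant. That path is constructed in section \ref{pathsec}.

\section{The local model.}\label{modelsec}
\subsection{Description.}
Fix $n\geq4$. The circle acts on $\C^2\times\C^2\times\C^{n-3}$ by $(e^{i\theta}u,e^{-i\theta}v,e^{-i\theta}w)$ and preserves the form $\vartheta=\frac1{2\pi}\mathrm{Im}(\bar u\cdot du+\bar v\cdot dv+\bar w\cdot dw)$. Here the dot is the complex bilinear product. For $\lambda\in\R$, the reduced space
$$
Q_\lambda:=\{|u|^2-|v|^2-|w|^2=\lambda,\ u\neq0\}/S^1
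$$
carries a K\"ahler form $\sigma_\lambda$ induced by $d\vartheta$. As a complex manifold it is an open subset of the bundle $\co(-1)^{n-1}$ over $\P^1\ni[u]$, and it is the whole bundle if $\lambda>0$. The function $q:=u\cdot v$ is a holomorphic submersion on $Q_\lambda$.

We parametrize the levels of $q$ by the vector bundle
$$
N:=\{(\hat u,v',w)\ |\ |\hat u|=1,\ \hat u\cdot v'=0\}/S^1\longrightarrow\P^1 .
$$
Write $\xi=(v',w)$ and let $S=\{\xi=0\}$ be the zero section. For $s\in\C$ put
$$
\Phi_{s,\lambda}[\hat u,v',w]:=\Big[r\hat u,\ \frac sr\,\overline{\hat u}+v',\ w\Big],\qquad\text{where }r>0,\quad r^2-\frac{|s|^2}{r^2}=\lambda+|\xi|^2 .
$$
This is defined, and smooth in all variables, wherever $s\neq0$ or $\lambda+|\xi|^2>0$. It is a diffeomorphism from its domain onto $q^{-1}(s)\subset Q_\lambda$, and it commutes with the projections to $\P^1$. In particular it sends the fibres of $N$ to complex submanifolds. The form $\Phi_{s,\lambda}^*\sigma_\lambda$ gives $S$ the area $\lambda$ and, by adjunction, the Chern number $3-n$.

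Let $\A:=\R/\Z\times\R$, with coordinates $(x,y)$. We set
$$
V:=N\times\A,\qquad V_R:=\{|\xi|\leq R,\ |y|\leq R\},\qquad Z:=S\times\{y=0\}\simeq S^2\times S^1 .
$$
We also fix the union $H\subset N$ of $k\geq0$ distinct fibres. The hypersurface $H\times\A$ will be the trace of an exceptional divisor.

\subsection{Twisted forms and their spheres.}\label{twistsec}
Choose a smooth non-decreasing function $\chi(y)$, equal to $0$ for $y\leq-\frac12$ and to $1$ for $y\geq\frac12$, with $\chi(0)=\frac12$ and $\chi'(0)>0$. For a small $s_*>0$ and $t\in[0,1]$, let
$$
s_t(y):=s_*\big(1-t+te^{2\pi i\chi(y)}\big).
$$
The map $(t,y)\mapsto s_t(y)$ vanishes only at $(\frac12,0)$, and it is a local diffeomorphism there. Define
$$
\Psi_{t,\lambda}(m,x,y):=\Phi_{s_t(y),\lambda}(m),\qquad \Theta_{t,\lambda}:=\Psi_{t,\lambda}^*\sigma_\lambda+dx\wedge dy .
$$
We always assume $|\lambda|\leq\frac18$. These objects are defined on all of $V$ if $t\neq\frac12$ or $\lambda>0$. In the remaining case they are defined off the set $\{y=0,\ |\xi|^2\leq-\lambda\}$, which lies in the interior of $V_{1/2}$.

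The form $\Psi_{t,\lambda}^*\sigma_\lambda$ is symplectic on each $N\times\{(x,y)\}$ and does not involve $dx$. Its kernel is therefore a plane field transverse to these fibres, on which $\Theta_{t,\lambda}=dx\wedge dy$. Hence $\Theta_{t,\lambda}$ is symplectic. The same argument applies to its restriction to $H\times\A$.

We now make the twisting compactly supported. The formula for $\Psi_{t,\lambda}$ makes sense before dividing by $S^1$. The difference $\Psi_{t,\lambda}^*\vartheta-\Psi_{0,\lambda}^*\vartheta$ is invariant and vanishes along the orbits, so it descends to a $1$-form $\zeta_{t,\lambda}$ on $V$. It vanishes for $|y|\geq\frac12$. Take a cut-off function $\beta(|\xi|)$, equal to $1$ near $\{|\xi|\leq1\}$ and to $0$ for $|\xi|\geq\frac32$, and put
$$
\Theta'_{t,\lambda}:=\Theta_{0,\lambda}+d(\beta\zeta_{t,\lambda}).
$$
This form equals $\Theta_{t,\lambda}$ near $\{|\xi|\leq1\}$ and $\Theta_{0,\lambda}$ outside $V_{3/2}$. On the shell $\{1\leq|\xi|\leq\frac32\}$ the maps $\Phi_{s,\lambda}$ are smooth up to $s=0$. So as $s_*\to0$, the form $d(\beta\zeta_{t,\lambda})$ tends uniformly to $0$ on the shell, while $\Theta_{0,\lambda}$ and its restriction to $H\times\A$ have non-degenerate limits. We fix $s_*$ so small that \emph{all the forms $\Theta'_{t,\lambda}$ are symplectic, and symplectic on $H\times\A$}.

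Let $J_{t,\lambda}$ be the following almost complex structure. On each fibre $N\times\{(x,y)\}$ it is pulled back from $Q_\lambda$ by $\Psi_{t,\lambda}$. On the transverse plane field above it lifts the complex structure of $\A$. It is tamed by $\Theta_{t,\lambda}$.

\begin{lemma}\label{spheres}
Assume $t\neq\frac12$ or $\lambda>0$. Non-constant $J_{t,\lambda}$-holomorphic spheres in $V$ exist only for $t=\frac12$, and they are the covers of the spheres $S\times\{(x,0)\}$. For fixed $\lambda>0$, these embedded spheres are regular for the family $(J_{t,\lambda})_{t\in[0,1]}$.
\end{lemma}

\begin{proof}
The projection to $\A$ is holomorphic, so a sphere lies in one fibre, that is in $q^{-1}(s_t(y))\subset\co(-1)^{n-1}$. The only compact curve of this bundle is its zero section, on which $q=0$. This proves the first assertion.

Write $N_0=q^{-1}(0)$. The linearized operator along $S\times\{(x,0)\}$ is triangular. On $T\A$ it is the standard $\bar\partial$-operator, which is onto and has the constants as kernel. On the tangent bundle of the fibre its cokernel is $H^1(S,TN_0)$. A variation of $(t,y)$ maps to this cokernel by the differential of $s_t(y)$, which is invertible, followed by the connecting map $\C\to H^1(S,TN_0)$ of the sequence
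$$
0\longrightarrow TN_0|_S\longrightarrow TQ_\lambda|_S\overset{dq}{\longrightarrow}\co\longrightarrow0 .
$$
The connecting map is onto, because $TQ_\lambda|_S=\co(2)\oplus\co(-1)^{n-1}$ has no $H^1$.
\end{proof}

\subsection{Liouville fields.}
The submanifold $Z$ is isotropic for $\Theta_{0,0}$, since $v=\bar u$ and $w=0$ on $\Phi_{s_*,0}(S)$. The next lemma shows that, up to scale, the whole model fits in any neighbourhood of $Z$.

\begin{lemma}\label{shrink}
For every neighbourhood $U$ of $Z$ there are $\kappa>0$ and an embedding $j:V_3\to U$, isotopic in $V$ to the inclusion, with $j^*\Theta_{0,0}=\kappa\Theta_{0,0}$ and $j^{-1}(H\times\A)=V_3\cap(H\times\A)$.
\end{lemma}

\begin{proof}
Identify $N$ with the complex submanifold $q^{-1}(s_*)$ of the K\"ahler cone $Q_0$. The Liouville field of the cone is the gradient of a positive multiple $\phi$ of $|u|^2$. So $Y:=\nabla(\phi|_N)$ is a Liouville field on $N$. The function $\phi|_N$ is a function of $|\xi|^2$ with positive derivative. Along $H$, split $Y=Y^\top+Y^\perp$ into tangent and normal parts. Neither $Y$ nor $Y^\top$ vanishes outside $S$.

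Since $H$ is complex, $Y^\perp$ is symplectically orthogonal to $H$. Hence there is a function $f$, vanishing on $H$, whose Hamiltonian field $X_f$ equals $Y^\perp$ along $H$. Let $d_H$ be the distance to $H$. Take a logarithmic cut-off function $\psi$ with values in $[0,1]$, equal to $1$ near $H$, supported in $\{d_H<\eps\}$, with $|d\psi|\leq\eps/d_H$. The Liouville field
$$
Y':=Y-X_{\psi f}=Y-\psi X_f+O(\eps)
$$
is tangent to $H$. Fix $\eta>0$ and work on the compact set $\{\eta\leq|\xi|\leq3\}$. Off the support of $\psi$ we have $d\phi(Y')=|Y|^2$. On this support we have $d\phi(Y')\geq\min|Y^\top|^2-O(\eps)$. So $d\phi(Y')>0$ if $\eps$ is small.

The backward flow of $Y'+y\partial_y$ therefore carries $V_3$ into $V_\eta$ in finite time. It rescales $\Theta_{0,0}$ and preserves $H\times\A$.
\end{proof}

\section{Counting spheres along a path of forms.}\label{countsec}
\subsection{The invariant.}
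Let $X$ be a closed $2n$-manifold. Cohomology has real coefficients. By a \emph{path} we mean a smooth family $(\Om_\tau,J_\tau)_{\tau\in[0,1]}$ of symplectic forms and tame almost complex structures, constant near both ends. The genus $0$ Gromov--Witten invariants do not depend on $\tau$. For $C\in H_2(X;\Z)$ we define the class $(\gamma*\gamma')_C$, of degree $\deg\gamma+\deg\gamma'-2c_1(C)$, by
$$
\int_X(\gamma*\gamma')_C\cup\gamma''=\langle\gamma,\gamma',\gamma''\rangle_C .
$$
For $C=0$ it is the cup product.

Let $T:=\R/2\Z\times\R/\Z$, with coordinates $\tau\in[-1,1]$ and $\theta$. Give $X\times T$ the almost complex structure $J_{|\tau|}\oplus i$. For $A\in H_2(X;\Z)$, let $\cm_m(A)$ be the space of stable maps of genus $0$ to $X\times T$, in the class $A$, with $m$ marked points. Each of them lies in one fibre $X\times\{pt\}$, where its area $\Om_{|\tau|}(A)$ is bounded. So $\cm_m(A)$ is compact. It carries a virtual fundamental class, which is a linear form $\int$ on its \v{C}ech cohomology of degree $2(n-2+c_1(A)+m)$. We use the following standard properties \cite{fukayaono,litian}, which underlie the axioms of \cite{km}.

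\begin{itemize}
\item[(V1)] If $\cm_0(A)$ consists of regular embedded spheres, the virtual class of $\cm_m(A)$ is its ordinary fundamental class.
\item[(V2)] The image of the virtual class under the evaluation map does not change when the path is deformed. For a constant path it is the product of the Gromov--Witten class of $X$ with $[T]$.
\item[(V3)] Let $A\neq0$, $\gamma\in H^2(X)$ and $\Xi\in H^*(\cm_2(A))$. The integral over $\cm_3(A)$ of $\ev_3^*\gamma$ times the pull-back of $\Xi$ equals $\gamma(A)\int\Xi$.
\item[(V4)] Let $\Xi\in H^*(\cm_4(A))$, and divide the four marked points into two pairs. Let $\mathrm{gl}$ be the corresponding gluing map, and $\Delta$ the Thom class of the diagonal of $X\times T$, pulled back by the evaluations at the node. The number
$$
\sum_{A_1+A_2=A}\int_{\cm_3(A_1)\times\cm_3(A_2)}\mathrm{gl}^*\Xi\cup\Delta
$$
does not depend on the division into pairs.
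\end{itemize}

Our almost complex structure is tamed only fibre by fibre. This suffices, because the virtual class is built from local charts on the moduli space and the symplectic form serves only to ensure Gromov compactness. The same setting, with a varying cohomology class, is used for the family invariants of \cite{bryanleung}.

Assume from now on that $[\Om_0]=[\Om_1]$. We call a class $A$ \emph{negative} if $A\neq0$ and $\Om_0(A)\leq0$. Such a class has no holomorphic representative over $\tau=0$ or $\tau=\pm1$. The indicator function $\mathbf 1_+$ of $\{0<\tau<1\}$ is then locally constant on $\cm_m(A)$.

\begin{definition}
For a negative class $A$ and $\gamma_1,\gamma_2,\gamma_3\in H^*(X)$, put
$$
I_A(\gamma_1,\gamma_2,\gamma_3):=\int_{\cm_3(A)}\mathbf 1_+\,[d\theta]\cup\ev_1^*\gamma_1\cup\ev_2^*\gamma_2\cup\ev_3^*\gamma_3 .
$$
For the other classes put $I_A:=0$.
\end{definition}

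Thus $I_A$ integrates over the odd-dimensional space of all the spheres of class $A$ met along the path. It is graded symmetric. By (V3), for $\gamma,\gamma'\in H^2(X)$,
\begin{equation}\label{divisor}
\gamma'(A)\,I_A(\gamma,\gamma_2,\gamma_3)=\gamma(A)\,I_A(\gamma',\gamma_2,\gamma_3).
\end{equation}

\subsection{The relation.}
We shall only use the next proposition to show that one term vanishes when all the others do, so we do not specify the signs.

\begin{prop}\label{wdvv}
For a negative class $A$ and homogeneous $\gamma_1,\dots,\gamma_4\in H^*(X)$,
\begin{multline*}
\sum_C\Big(\pm I_{A-C}\big((\gamma_1*\gamma_2)_C,\gamma_3,\gamma_4\big)\pm I_{A-C}\big(\gamma_1,\gamma_2,(\gamma_3*\gamma_4)_C\big)\Big)\\
=\sum_C\Big(\pm I_{A-C}\big((\gamma_1*\gamma_3)_C,\gamma_2,\gamma_4\big)\pm I_{A-C}\big(\gamma_1,\gamma_3,(\gamma_2*\gamma_4)_C\big)\Big).
\end{multline*}
A class $C$ contributes only if $\Om_\tau(C)<\Om_\tau(A)$ for some $\tau$.
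\end{prop}

\begin{proof}
Apply (V4) to $\Xi=\mathbf 1_+[d\theta]\cup\prod\ev_i^*\gamma_i$. Consider the division $\{1,2\},\{3,4\}$ and a splitting $A=A_1+A_2$. At least one of $A_1$, $A_2$ is negative.

If $A_1$ is negative, $\mathbf 1_+[d\theta]$ is pulled back from $\cm_3(A_1)$, and we may integrate over $\cm_3(A_2)$ first. Deform the path to a constant one and use (V2). This integration then produces the pull-back of $(\gamma_3*\gamma_4)_{A_2}$ to $X\times T$. So the term equals $\pm I_{A_1}(\gamma_1,\gamma_2,(\gamma_3*\gamma_4)_{A_2})$. If $A_2$ is negative, it equals $\pm I_{A_2}((\gamma_1*\gamma_2)_{A_1},\gamma_3,\gamma_4)$ in the same way. If both are negative, both expressions vanish, since a negative class has no Gromov--Witten invariants.

Summing over the splittings gives the left-hand side. The division $\{1,3\},\{2,4\}$ gives the right-hand side. Finally, if $I_{A-C}\neq0$ then $A-C$ is represented for some $J_\tau$, so $\Om_\tau(A-C)>0$.
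\end{proof}

\section{Applications to embeddings of balls.}\label{applisec}
Both proofs have the same three steps.
\begin{itemize}
\item Blow up a ball, and twist the form along a path for which some $I_D$ is non-zero.
\item Assume that the twisted side contains the large ball we want to exclude. Prolong the path at both ends by enlarging the ball, until a class $D+C$ becomes negative.
\item Apply proposition \ref{wdvv} to $D+C$ and conclude that $I_D=0$.
\end{itemize}

\subsection{Preliminaries: blow-ups and twisted paths.}\label{blowsec}
We recall some facts from \cite{mcpo} and \cite[section 7.1]{mcsa}. Blowing up a ball of capacity $c$ in $(M,\om)$ gives a manifold $X$ with an exceptional divisor $E\simeq\P^{n-1}$ and a symplectic form in the class $[\om]-cE$. We use the same letter for a divisor and its Poincar\'e dual, and we regard $H^*(M)$ and $H_2(M)$ as subgroups of $H^*(X)$ and $H_2(X)$. The class $e$ of a line in $E$ satisfies $E\cdot e=-1$ and $c_1(e)=n-1$.

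A smooth family of symplectic forms on $M$ and of balls, with varying capacity, gives a smooth family of forms on $X$. Any two balls in a connected $M$ belong to such a family, since one can shrink them until they are isotopic.

Conversely, consider a smooth family of symplectic forms on $X$ which starts with a blow-up form and keeps $E$ symplectic. By Moser's theorem and the symplectic neighbourhood theorem, $E$ and its neighbourhood remain standard. So the family can be blown down to a family of symplectic forms and of balls on $M$. If the cohomology class on $M$ is constant, Moser's theorem identifies all these forms with $\om$.

The next proposition provides the first step. It is proved in section \ref{pathsec}.

\begin{prop}\label{path}
Let $M$ be closed and simply connected, of dimension $2n\geq8$, and let $b\in H^3(M)$ be non-zero. Let $(X,\Om)$ be the blow-up of a ball in $(M,\om)$, and let $D\in H_2(X;\Z)$ satisfy
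$$
\Om(D)=0,\qquad c_1(D)=3-n,\qquad E\cdot D\geq0 .
$$
Fix $\eps>0$ and $\nu\in H^2(X)$ with $\nu(D)>0$. Then every symplectic form $\Om_0$ which is $C^0$-close enough to $\Om$ and satisfies $\Om_0(D)\leq0$ is the origin of a path such that:
\begin{enumerate}
\item[i)] $[\Om_1]=[\Om_0]$, and $[\Om_\tau]\in[\Om_0]+[0,\eps]\,\nu$ for all $\tau$;
\item[ii)] $E$ is symplectic for all the forms $\Om_\tau$;
\item[iii)] there is $\mu\neq0$ with $I_D(\gamma,\gamma',b)=\mu\,\gamma(D)\gamma'(D)$ for all $\gamma,\gamma'\in H^2(X)$.
\end{enumerate}
Property iii) persists if the path is prolonged by forms that give $D$ non-positive area, the two new ends being cohomologous.
\end{prop}

\subsection{Balls that do not extend: proof of theorem \ref{stuck}.}
Write $a:=[\om]$ and fix a non-zero $b\in H^3(M)$.

\medskip\noindent\emph{Step 1: the constant $c_0$.}
Fix a ball in $M$, of capacity larger than some $2c_*>0$, and a tame $J$ which is standard on it. Let $\hbar>0$ be a lower bound for the areas of the non-constant $J$-spheres. The lift of $J$ to $X$ is tamed by blow-up forms in the classes $a-tE$, for $0<t\leq2c_*$. The class $C$ of a holomorphic sphere not contained in $E$ therefore satisfies $a(C)\geq\hbar$ and $a(C)>2c_*\,E\cdot C\geq0$. Hence $(a-tE)(C)\geq\hbar/2$ for $0<t\leq c_*$.

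Put $c_0:=\min(c_*/2,\hbar/4)$. If $0<t<2c_0$, every stable map whose area for $a-tE$ is positive and less than $2c_0$ lies in $E$.

\medskip\noindent\emph{Step 2: the ball.}
Let $k$, $A$ and $c$ be as in the theorem, and $c':=\frac k{k-1}c\leq2c$. Blow up the concentric ball of capacity $c$ in the ball of step 1. The class $D:=A-ke$ has area $0$, Chern number $3-n$, and $E\cdot D=k$. Apply proposition \ref{path} with $\Om_0=\Om$, $\nu=E$ and $\eps<c/k$. After blowing down, the cohomology class on $M$ is constant along the path. So $\Om_1$ is the blow-up of an embedding $\psi:B(c)\hookrightarrow(M,\om)$.

Assume that $\psi$ extends to $B(c')$. Prolong the path after $\Om_1$ by letting the capacity grow from $c$ to $c'$ inside this extension. Prolong it before $\Om_0$ in the same way, using the ball of step 1. Both ends now have the class $a-c'E$, and
\begin{equation}\label{nonzero}
I_D(E,a,b)=\mu\,k\,a(A)\neq0 .
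\end{equation}

\medskip\noindent\emph{Step 3: the contradiction.}
The class $A':=D+e=A-(k-1)e$ has area $kc-(k-1)c'=0$ at both ends, so it is negative. Along the path $[\Om_\tau]=a-c_\tau E$ with $c-\eps\leq c_\tau\leq2c$, so $\Om_\tau(A')<2c$. By step 1, the only classes that contribute to the relation for $A'$ are $C=je$ with $j\geq0$, and for $j\geq1$ their stable maps lie in $E$.

For $j\geq1$ the class $(\gamma*\gamma')_{je}$ thus vanishes if $\gamma$ or $\gamma'$ lies in $H^{>0}(M)$. It is supported on $E$, so it also vanishes if its degree is less than $2$. Among the classes $(E*E^i)_{je}$ with $1\leq i\leq n-1$ and $j\geq1$, this leaves only
$$
(E*E^{n-1})_e=\pm E .
$$
This equality holds because the lines of $E$ are regular and exactly one of them passes through two given points. Recall also that $E\cup H^{>0}(M)=0$, and note that $a^{n-1}b=0$ for degree reasons. Finally $E\cdot A'=k-1$ and $a(A')=kc$ are non-zero. So by (\ref{divisor}) we may exchange the insertions $E$ and $a$ in $I_{A'}$, at the cost of a non-zero factor.

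We apply proposition \ref{wdvv} to $A'$ three times. With the insertions $(a,a^{n-1},E,b)$ it gives $I_{A'}(a^n,E,b)=0$. Since $a^n$ spans $H^{2n}(X)$,
\begin{equation}\label{first}
I_{A'}(E^n,a,b)=0 .
\end{equation}
With the insertions $(E,E^i,a,a^{n-1-i}b)$, where $1\leq i\leq n-2$, it gives
$$
I_{A'}(E^{i+1},a,a^{n-1-i}b)=\pm I_{A'}(E,E^i,a^{n-i}b).
$$
The right-hand side vanishes for $i=1$. The left-hand side for $i$ is a non-zero multiple of the right-hand side for $i+1$. By induction,
\begin{equation}\label{second}
I_{A'}(E,E^{n-1},ab)=0 .
\end{equation}
With the insertions $(E,E^{n-1},a,b)$ the class $C=e$ contributes, and we get
$$
I_{A'}(E^n,a,b)\pm I_{A'}(E,E^{n-1},ab)\pm I_D(E,a,b)=0 .
$$
Together with (\ref{first}) and (\ref{second}), this contradicts (\ref{nonzero}). \hfill$\square$

\begin{proof}[Proof of the corollary]
Let $A_1\in H_2(M;\Z)$ satisfy $c_1(A_1)>0$. The classes $A_0+j(n-1)A_1$ satisfy the condition on $c_1$ in theorem \ref{stuck} with $k_j=k_0+jc_1(A_1)$, which tends to infinity. The corresponding capacities tend to $(n-1)\om(A_1)/c_1(A_1)$. Since $c_1$ and $[\om]$ are independent, these limits are dense in $\R$ as $A_1$ varies.
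\end{proof}

\subsection{The Gromov width: proof of theorem \ref{width}.}
\noindent\emph{Step 1: the manifold.}
Let $P$ be the blow-up of $\P^n$ along a linear subspace of codimension $2$. It has a projection $\pi:P\to\P^1$ with fibre $\P^{n-1}$. Let $h$ be the pull-back of the hyperplane class of $\P^n$, and let $a$ now denote the class of a fibre. Let $M$ be the blow-up of $P$ along a smooth plane cubic $\Gamma\subset\pi^{-1}(\infty)$, with exceptional divisor $G$. Then $M$ is rational and simply connected, and
$$
c_1(M)=nh+a-(n-2)G .
$$
Let $(L,F,f)$ be the basis of $H_2(M;\Z)$ dual to $(h,a,-G)$. Thus $L$ is a line in a general fibre of $\pi$, and $f$ is a line in a fibre of $G\to\Gamma$. The odd cohomology is
$$
H^{\mathrm{odd}}(M)=\bigoplus_{j=0}^{n-3}G^j\cup H^3(M),\qquad H^3(M)\simeq H^1(\Gamma)\neq0 .
$$
It is supported on $G$. It is annihilated by $h$ and $a$, whose restrictions to $G$ come from $H^2(\Gamma)$. Fix a non-zero $b\in H^3(M)$.

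The K\"ahler form $\om_{\rm FS}+R\,\pi^*\om_{\rm FS}$ on $P$, in the class $h+Ra$, is toric. Its polytope is
$$
\{y_i\geq0,\quad y_1+\dots+y_{n-1}\leq1,\quad y_n\leq R+y_1\},
$$
and $\pi^{-1}(\infty)$ lies over the facet $\{y_n=R+y_1\}$. The simplex $\{y_1+\dots+y_n<1\}$ gives an open ball of capacity $1$, centred at a point $p\in\pi^{-1}(0)$. For $R\in[3,4]$ these balls avoid a fixed neighbourhood of $\pi^{-1}(\infty)$. Performing the K\"ahler blow-up of $\Gamma$ inside that neighbourhood, we obtain $\rho_*\in(0,\frac1{12})$ and a smooth family of K\"ahler forms on $M$,
$$
\om_{R,\rho}\in h+Ra-\rho G,\qquad(R,\rho)\in\mathcal U:=(3,4)\times(0,\rho_*),
$$
each containing an open ball of capacity $1$. We call it the toric ball.

\medskip\noindent\emph{Step 2: the quantum products.}
Let $X$ be the complex blow-up of $M$ at $p$.

\begin{lemma}\label{products}
Let $\alpha=h+Ra-\rho G-cE$, with $(R,\rho)\in\mathcal U$ and $0<c<1$. Let $C\neq0$ satisfy $\alpha(C)<\frac32$. Then:
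\begin{enumerate}
\item[i)] $(a*\gamma)_C=0$ for all $\gamma$, and $(E*G)_C=0$;
\item[ii)] $(E*h)_C=0$ unless $C=L-e$, and $(E*h)_{L-e}=a-E$;
\item[iii)] $(h*b)_C=0$ unless $C=L-2f$, in which case it has degree $2n-3$;
\item[iv)] if moreover $\alpha(C)<\frac34$, then $(G*b')_C=0$ for all $b'\in H^{2n-5}(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The classes $a-G$ and $a-E$ are those of the proper transforms of the fibres over $\infty$ and $0$. An irreducible curve not contained in a fibre meets them non-negatively, so its area is at least $R-\rho-c>\frac32$. The rational curves contained in fibres have the following classes, with $d\geq0$: over $0$ they are $dL-je$ with $j\leq d$; over $\infty$ they are $dL-jf$ with $j\leq3d$, because $\Gamma$ is cut out by cubics; elsewhere they are $dL$. All of them have positive area. Hence every stable map in the class $C$ lies in a single fibre. This gives i), by the divisor axiom and because $E$ and $G$ lie in different fibres.

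If $(E*h)_C\neq0$, then $C=dL-je$ with $d\geq1$ and $j\leq d$. This product is supported on a fibre, so its degree $4-2c_1(C)$ is at least $2$. As $c_1(C)=d+(n-1)(d-j)$, we get $C=L-e$. The stable maps in this class are the proper transforms of the lines through $p$. Their normal bundle is $\co^{n-2}\oplus\co(-1)$, so they are regular, and they sweep out the divisor $a-E$ once. This proves ii).

In iii) and iv) a contributing stable map meets $G$. So $C=dL-jf$ and $\alpha(C)\geq\frac34d$. In iii) we get $d=1$, by this bound and the divisor axiom. The degree of $(h*b)_C$ is then $5-2n+2j(n-2)$. It lies in the range $[3,2n-3]$ of the odd cohomology only for $j=2$. In iv) we get $C=jf$ with $j\geq1$. The degree of $(G*b')_C$ is then $2n-3-2j(n-2)\leq1$, so this class vanishes.
\end{proof}

By ii), the class $L-e$ has positive area in every symplectic blow-up of $(M,\om_{R,\rho})$. Therefore $w(M,\om_{R,\rho})=1$.

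\medskip\noindent\emph{Step 3: the twisted forms.}
For integers $i,j$, the class
$$
D=iL+jf-\big(ni+(n-2)j+n-3\big)F
$$
has $c_1(D)=3-n$. When $a(D)\neq0$, its area vanishes exactly for
$$
R=\frac{i+\rho j}{ni+(n-2)j+n-3}.
$$
Let $(i,j)$ run over the multiples of a given pair $(i_0,j_0)$. Then this quotient tends to $(i_0+\rho j_0)/(ni_0+(n-2)j_0)$. These limits are dense in $\R$, because $\rho\neq\frac{n-2}n$. So the points of $\mathcal U$ at which some such $D$ has area $0$ are dense.

Fix one of these points, the corresponding class $D$, and $c\in(0,1)$. Blow up the concentric ball of capacity $c$ in the toric ball. Apply proposition \ref{path} with $\nu=\pm a$ and $\eps$ small. For $\Om_0$ take the analogous blow-up of $\om_{R,\rho}$, where $(R,\rho)$ is any nearby point such that
$$
\om_{R,\rho}(D)=-\delta<0 .
$$
Blowing down $\Om_1$ gives a form $\om'$ on $M$. It is cohomologous and deformation equivalent to $\om_{R,\rho}$, and it contains a ball of capacity $c$. We claim that
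\begin{equation}\label{bound}
c\leq w(M,\om')\leq1-\delta .
\end{equation}

\medskip\noindent\emph{Step 4: the upper bound.}
Assume that $(M,\om')$ contains a ball of capacity $c'\in(1-\delta,1)$. Join it to the ball of capacity $c$ by a family of balls of capacities less than $1$, and prolong the path after $\Om_1$ by their blow-ups. Prolong the path before $\Om_0$ by changing the capacity from $c$ to $c'$ inside the toric ball. The class $D$ has area $-\delta$ along both additions, so
\begin{equation}\label{nonzero2}
I_D(a-E,a,b)=\mu\,a(D)^2\neq0 .
\end{equation}

Both ends now have the class $[\om_{R,\rho}]-c'E$. So the classes
$$
A_1:=D+L-e\qquad\text{and}\qquad A_2:=D+2f-e
$$
are negative. Since $\eps$ is small, all the classes $[\Om_\tau]$ are of the type considered in lemma \ref{products}, and $\Om_\tau(D)<\frac14$. Hence $\Om_\tau(A_1)<\frac32$ and $\Om_\tau(A_2)<\frac34$ for all $\tau$.

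Apply proposition \ref{wdvv} to $A_2$ with the insertions $(E,a,G,b')$, where $b'\in H^{2n-5}(X)$. By i) and iv), only $C=0$ contributes. The products $Ea$, $EG$ and $ab'$ vanish, so $I_{A_2}(E,a,Gb')=0$. Every class of degree $2n-3$ has the form $Gb'$, and therefore
\begin{equation}\label{third}
I_{A_2}(E,a,\cdot)=0\quad\text{on }H^{2n-3}(X).
\end{equation}
Now apply proposition \ref{wdvv} to $A_1$ with the insertions $(E,h,a,b)$. The four cup products $Eh$, $ab$, $Ea$ and $hb$ vanish. By i), ii) and iii), the relation reduces to
$$
I_D(a-E,a,b)=\pm I_{A_2}\big(E,a,(h*b)_{L-2f}\big).
$$
The right-hand side vanishes by (\ref{third}). This contradicts (\ref{nonzero2}) and proves (\ref{bound}).

\medskip\noindent\emph{Step 5: infinitely many widths.}
Take $c=1-\frac1m$ with $m\geq2$. By steps 3 and 4, there is an open dense set $\mathcal U_m\subset\mathcal U$ on which some form, cohomologous and deformation equivalent to $\om_{R,\rho}$, has width in $[1-\frac1m,1)$. By Baire's theorem the sets $\mathcal U_m$ have a common point. At such a point these widths are less than $1$ and tend to $1$, so a subsequence is strictly increasing. \hfill$\square$

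\medskip
Since $\mathcal U_2$ is open, it contains rational points. After rescaling, property (A) therefore fails for integral classes as well.

\section{Construction of the twisted path.}\label{pathsec}
We now prove proposition \ref{path}, using the local model with $k:=E\cdot D$.

\subsection{Embedding the model.}
We need the relative $h$-principle for subcritical isotropic immersions (see \cite[3.4.2]{gromov} and \cite[14.1]{elmi}).

\begin{thm*}[Gromov]
Let $K$ be a compact manifold of dimension less than $n$, and $g$ a map from $K$ to a symplectic manifold $(X',\Om)$ of dimension $2n$. Assume that $g$ is an isotropic immersion near $\partial K$, that $[g^*\Om]=0$ in $H^2(K,\partial K)$, and that $g$ is covered by an isotropic bundle monomorphism which equals $dg$ near $\partial K$. Then these data are homotopic, relative to a neighbourhood of $\partial K$, to an isotropic immersion and its differential.
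\end{thm*}

\begin{lemma}\label{embed}
There are $\kappa>0$ and an embedding $\iota:V_3\to X$ such that
$$
\iota^*\Om=\kappa\Theta_{0,0},\qquad\iota^{-1}(E)=V_3\cap(H\times\A),\qquad\iota_*[S]=D,\qquad\int_Z\iota^*b\neq0 .
$$
\end{lemma}

\begin{proof}
By lemma \ref{shrink}, it is enough to embed some neighbourhood of $Z$ symplectically with the last three properties. Write $Z=S\times S^1$ and $S\cap H=\{p_1,\dots,p_k\}$.

\medskip\noindent\emph{Step 1: near the divisor.}
Let $W$ be a tubular neighbourhood of $E$, so that $W\setminus E$ retracts onto $S^{2n-1}$. Take a Darboux chart $U\times U'\subset\C^{n-1}\times\C$ in $W$, a product of small balls, in which $E=\{z_1=0\}$. Embed neighbourhoods of the points $p_i\in N$ symplectically into $U$, with disjoint images, so that $H$ corresponds to $\{z_1=0\}$. Embed a neighbourhood of $\{y=0\}\subset\A$ symplectically into $U'$. The product $\iota_0$ of these maps is the required embedding near the circles $\{p_i\}\times S^1$.

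\medskip\noindent\emph{Step 2: a formal extension.}
Let $S'\subset S$ be a closed disc with the points $p_i$ in its interior. Extend the germs at the $p_i$ to a map $S'\to U$ along which $z_1$ vanishes only at the $p_i$. Extend their differentials to a symplectic trivialization of $TN|_{S'}$. Taking the product with the circle, we get a map $g:S'\times S^1\to X$ covered by a symplectic bundle isomorphism $TV\to g^*TX$.

The torus $\partial S'\times S^1$ is mapped into $W\setminus E$. So $g$ extends over the remaining solid torus of $Z$ with values in $W\setminus E$, and we can take it constant on a smaller solid torus. At this stage $g(S)$ lies in $W$ and meets $E$ positively at $k$ points, so $g_*[S]=-ke$.

The smaller solid torus modulo its boundary is homotopy equivalent to $S^2\vee S^3$. We may therefore modify $g$ on it by arbitrary elements of $\pi_2$ and $\pi_3$ of $X\setminus E\simeq M\setminus\{pt\}$. This space is simply connected, so by Hurewicz's theorem these groups surject onto $H_2(M;\Z)$ and $H_3(M;\Z)$. We can thus arrange that $g_*[S]=D$ and $\int_Zg^*b\neq0$.

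The bundle isomorphism extends from $S'\times S^1$ to $Z$. Indeed, the obstruction on the $2$-cell is the difference of the two Chern numbers on $S$, and both equal $3-n$. The obstruction on the $3$-cell lies in $\pi_2(U(n))=0$.

\medskip\noindent\emph{Step 3: the $h$-principle.}
The group $H_2\big(Z,\bigcup_i\{p_i\}\times S^1\big)$ is generated by $S$ and by the products with $S^1$ of arcs in $S'$ joining the $p_i$. The form $g^*\Om$ integrates to $\Om(D)=0$ on $S$. It vanishes on the annuli, where $g$ is a product of two curves in $U$ and $U'$.

Since $\dim Z=3<n$, Gromov's theorem applies in $X\setminus E$ to the complement in $Z$ of small neighbourhoods of the circles. It makes $g$ an isotropic immersion, and a generic perturbation makes it an embedding. The bundle isomorphism follows the homotopy, so we may assume that it extends $dg$. Weinstein's isotropic neighbourhood theorem, applied relative to a neighbourhood of the circles, extends $g$ and $\iota_0$ to a symplectic embedding near $Z$. After shrinking its domain, the preimage of $E$ is the trace of $H\times\A$.
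\end{proof}

\subsection{Proof of proposition \ref{path}.}
We identify $V_3$ with its image under $\iota$.

\medskip\noindent\emph{Step 1: the forms.}
For $\alpha\in H^2(X)$ close to $[\Om]$, put $\lambda:=\alpha(D)/\kappa$. As $H_2(V_3)$ is generated by $S$, the form $\kappa\Theta_{0,\lambda}$ represents the restriction of $\alpha$ to $V_3$. Cutting off a primitive of the difference, we find closed forms $\Om^\alpha$ in the class $\alpha$ which equal $\kappa\Theta_{0,\lambda}$ on $V_2$, depend smoothly on $\alpha$, and satisfy $\Om^{[\Om]}=\Om$. Let $\mathcal B\subset H^2(X)$ be a small closed ball around $[\Om]$. For $\alpha\in\mathcal B$ we have $|\lambda|\leq\frac18$, and $\Om^\alpha$ is symplectic on $X$ and on $E$. Define
$$
\Om^{t,\alpha}:=\begin{cases}\kappa\Theta'_{t,\lambda}&\text{on }V_2,\\ \Om^\alpha&\text{outside }V_{3/2}.\end{cases}
$$
By section \ref{twistsec}, this is a symplectic form on all of $X$ if $t\neq\frac12$ or $\alpha(D)>0$, and $E$ is symplectic for it. Its class is $\alpha$. Indeed $Z$ has codimension at least $5$, so $H^2(X)$ injects into $H^2(X\setminus V_2)$.

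\medskip\noindent\emph{Step 2: the spheres.}
Choose tame almost complex structures $J^{t,\alpha}$ which equal $J_{t,\lambda}$ on $V_1$ and are smooth in all variables wherever $\Om^{t,\alpha}$ is defined. Outside the interior of $V_{1/2}$, they form a compact family indexed by the whole of $[0,1]\times\mathcal B$. The monotonicity lemma thus gives $\hbar'>0$, independent of $(t,\alpha)$, such that every non-constant holomorphic sphere not contained in $V_1$ has area at least $\hbar'$.

Shrink $\mathcal B$ so that $\alpha(D)<\hbar'$ on it. Every stable map in the class $D$ then lies in $V_1$. By lemma \ref{spheres}, such a map exists only if $t=\frac12$ and $\alpha(D)>0$. It is then one of the embedded spheres $S\times\{(x,0)\}$.

\medskip\noindent\emph{Step 3: the path.}
Decrease $\eps$ so that $[\Om]+\eps\nu$ lies in the interior of $\mathcal B$. If $\Om_0$ is close enough to $\Om$, the classes $\alpha:=[\Om_0]$ and $\alpha_+:=\alpha+\eps\nu$ lie in $\mathcal B$, and $\alpha_+(D)>0$. Moreover the segment from $\Om_0$ to $\Om^\alpha=\Om^{0,\alpha}$ consists of forms which are symplectic on $X$ and on $E$. Our path follows this segment, and then the pairs $(\Om^{t,\cdot},J^{t,\cdot})$ along the three segments
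$$
(0,\alpha)\longrightarrow(0,\alpha_+)\longrightarrow(1,\alpha_+)\longrightarrow(1,\alpha).
$$
We parametrize it smoothly, with non-zero speed at $t=\frac12$. Properties i) and ii) hold by construction.

By step 2, the stable maps of class $D$ met along the path form a single circle of embedded spheres, which sweeps out $Z$ once. They are regular for the family by lemma \ref{spheres}. So (V1) gives
$$
I_D(\gamma,\gamma',b)=\pm\,\gamma(D)\,\gamma'(D)\int_Z\iota^*b ,
$$
and the last integral is non-zero by lemma \ref{embed}. This is iii). A prolongation along which $D$ has non-positive area adds no stable map in the class $D$, so it does not affect this computation. \hfill$\square$

\end{document}
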